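\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\len}{\operatorname{length}}

\begin{document}

\title[Smoothings and the Freeness of Plane Curves]{Smoothings of Cyclic Covers
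and the Freeness of Rational Cuspidal Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The freeness defect of a reduced complex plane curve is defined by its Jacobian
ideal. We show that it is bounded by the Euler characteristic of the complement
of the curve when that number is positive, and that it vanishes otherwise. In
particular, every rational cuspidal plane curve is free or nearly free, as
conjectured by Dimca and Sticlaru. The earlier approach to this conjecture needs
information on the Alexander polynomial. We avoid this by replacing the ordinary
cohomology of the cyclic multiple plane with a deformation stable substitute
related to the work of Banagl and Maxim on intersection spaces.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A reduced curve $C=\{f=0\}$ of degree $d$ in the complex projective plane can be
studied through the topology of its complement $U$, or through the vector fields
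tangent to it. These vector fields form a bundle $\cT(-\log C)$ of rank two, and
$C$ is called \emph{free} if the bundle splits. The failure to split is measured
by the \emph{freeness defect}
\[ \nu(C)=\max_j\ \dim H^1\bigl(\PP^2,\cT(-\log C)(j)\bigr). \]
Free curves are those with $\nu=0$, and curves with $\nu=1$ are called
\emph{nearly free}. The defect involves the Tjurina numbers of the singularities,
which are not topological invariants. Dimca and Sticlaru nevertheless conjectured
in \cite{DS1} that a purely topological condition forces it to be small:
\emph{every rational cuspidal curve, that is, every plane curve homeomorphic to
the $2$-sphere, is free or nearly free.}

They proved this when $d$ is even, when $d$ is a prime power, and when $\pi_1(U)$
is abelian. In \cite{DS2} they treated many further cases, including all degrees
$d\le 34$; see also the survey \cite{D2}. These results rest on a theorem of
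Walther \cite{W}, which bounds the groups defining $\nu(C)$ by monodromy
eigenspaces in the second cohomology of the affine surface $\{f=1\}$. The dimension
of such an eigenspace, for an eigenvalue $\lambda\ne1$, is $\chi(U)$ plus the
multiplicity of $\lambda$ as a root of the Alexander polynomial of $C$. The latter
depends on the position of the singularities. For irreducible curves it is known to
vanish when $\lambda$ has prime power order, and this is the origin of the
restrictions on $d$. To our knowledge, the conjecture has remained open for general
odd $d$. Our main result, Theorem \ref{main}, removes the Alexander polynomial from
the estimate, for all reduced curves.

\begin{thm*}
Every reduced curve $C\subset\PP^2$ satisfies
\[ \nu(C)\le\max\{\chi(\PP^2-C),\,0\}. \]
In particular, every rational cuspidal plane curve is free or nearly free, and
every curve with $\chi(\PP^2-C)\le0$ is free.
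\end{thm*}

The irreducible cubics give a first illustration. The complements of a smooth, a
nodal and a cuspidal cubic have Euler characteristics $3$, $2$ and $1$. The
freeness defects of these curves are also $3$, $2$ and $1$, so the bound is
attained in each case. Further examples appear in Section \ref{sec.ex}.

One step of the proof is related to an idea of Banagl and Maxim \cite{BM}. For a
projective hypersurface $V$ of dimension $n$ with isolated singularities, they
compare a smoothing $V_s$ with the intersection space $IV$, which is built by
truncating the links below a cut-off degree. They find that
\begin{equation}\label{eq.BM}
 b_n(IV)=b_n(V_s)-\rk(T-1),
\end{equation}
where $T$ is the sum of the local monodromy operators. In contrast with ordinary
and intersection homology, the position of the singularities plays no role here.
When $T$ is trivial, they also transport the limit mixed Hodge structure of the
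smoothing to $IV$. Like them, we use a smoothing, here of the surface $u^d=f(x,y,z)$. Only the
cohomological counterpart of $IV$ is needed, and we construct it directly in
Section \ref{sec.hodge}; a sheaf-theoretic version is due to Banagl, Budur and
Maxim \cite{BBM}. Its Hodge numbers bound the size of the Brieskorn lattices of $C$,
truncated strictly below a cut-off value, together with a monodromy term at the
cut-off. Locally, the same two quantities bound the difference between the Milnor
and Tjurina numbers (Lemma \ref{local}). This already proves the theorem when $C$
has no tangent vector field of degree less than $d/2$.

If there is such a vector field, its multiples improve the estimate by exactly the
amount required, except for those multiples that have zero divergence (Theorem
\ref{ineq}). In Section \ref{sec.main} we show that these can be compensated for,
unless $C$ is made up of members of a very special pencil. That case is then
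treated directly.

\medskip
\textbf{Notation.} Cohomology has complex coefficients. We write $S=\C[x,y,z]$, and
$S_j$ for the forms of degree $j$, with $S_j=0$ for $j<0$. The Euler vector field is
$E$, and we put $\vol=\dd x\wedge\dd y\wedge\dd z$ and $\Omega=\iota_E\vol$. The
singular set of $C$ is $\Sigma$, and coordinates are chosen so that $z\ne0$ on
$\Sigma$. The sums of the Milnor and Tjurina numbers of $C$ are $\mu(C)$ and
$\tau(C)$.

\section{Background on Free Curves}\label{sec.free}

A \emph{syzygy of degree $r$} of $f$ is a vector field $\xi$ on $\C^3$ with
coefficients in $S_r$ such that $\xi(f)=0$. The bundle $\cT(-\log C)(-1)$ is
isomorphic to the kernel of the map $\cO^3\to\cO(d-1)$ given by the partial
derivatives of $f$. Thus syzygies of degree $r$ are the sections of
$\cT(-\log C)(r-1)$. The kernel has Chern classes $c_1=1-d$ and
$c_2=(d-1)^2-\tau(C)$. Since
\[ \chi(U)=d^2-3d+3-\mu(C), \]
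it follows that for every integer $r$,
\begin{equation}\label{eq.c2}
\begin{aligned}
 c_2\bigl(\cT(-\log C)(r-1)\bigr)&=(d-1)^2-r(d-1-r)-\tau(C)\\
 &=\chi(U)+\mu(C)-\tau(C)-(r-1)(d-2-r).
\end{aligned}
\end{equation}

Let $J_f\subset S$ be the Jacobian ideal. Up to a shift of degrees, the groups
defining $\nu(C)$ are the graded pieces of $J_f^{\rm sat}/J_f$, which is the
module used in \cite{DS1}. The following formulae are due to Dimca
\cite[Theorem 1.2]{D1}.

\begin{thm}\label{dimca}
Let $r$ be the least degree of a nonzero syzygy of $f$. If $r<d/2$, then $\nu(C)$
is the number \eqref{eq.c2}. If $r\ge d/2$, then
\[ \nu(C)=\bigl\lceil\tfrac34(d-1)^2\bigr\rceil-\tau(C)
  =\chi(U)+\mu(C)-\tau(C)-\bigl\lfloor\tfrac14(d-3)^2\bigr\rfloor. \]
\end{thm}

Our task is therefore to bound $\mu(C)-\tau(C)$ from above. If $r=0$, then $C$ is a
union of concurrent lines, and is free. In particular, we may assume from now on
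that $d\ge2$.

\section{Background on Curve and Surface Singularities}\label{sec.sing}

Let $g:(\C^2,0)\to(\C,0)$ have an isolated critical point, with Milnor number $\mu$
and Tjurina number $\tau$. We list the results from the literature that will be
used.

\medskip\noindent
\textbf{(F1)} \emph{The Brieskorn lattice} \cite{V1,SS,Sa}. The lattice
$H=\Omega^2/(\dd g\wedge\dd\cO)$ is contained in the Gauss--Manin system $\cG$. The
operator $t$ acts on $H$ as multiplication by $g$, the operator $\partial_t$ is
invertible on $\cG$, and $\partial_t[\dd g\wedge\eta]=[\dd\eta]$. The quotient
\[ M=H/\partial_t^{-1}H=\Omega^2/(\dd g\wedge\Omega^1) \]
has dimension $\mu$. There is a decreasing filtration $\cV^\alpha$ of $\cG$ with
\[ t\cV^\alpha\subset\cV^{\alpha+1},\qquad
   \partial_t^{-1}\cV^\alpha=\cV^{\alpha+1},\qquad H\subset\cV^{>0}. \]
On $\Gr^\alpha_\cV\cG$ the operator $\partial_tt-\alpha$ is nilpotent. Its Jordan
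blocks are those of the monodromy of $g$ for the eigenvalue $e^{-2\pi i\alpha}$, and
they have size at most two. We write $n(\alpha)$ for the number of blocks of size
two. The \emph{spectral numbers} of $g$ are the numbers $\alpha\in(0,2)$, each
counted $\dim\Gr_\cV^\alpha M$ times. For $0<\beta<1$ we have
$\partial_t^{-1}H\subset\cV^\beta$. Hence the dimension of the \emph{truncation}
\[ H_{<\beta}=H/(H\cap\cV^\beta)\subset\cG/\cV^\beta \]
is the number of spectral numbers less than $\beta$.

\medskip\noindent
\textbf{(F2)} \emph{The residue pairing} \cite{Sa}, \cite[Chapter 10]{He}.
Grothendieck's residue pairing $\langle\ ,\ \rangle$ on $M$ is symmetric and
nondegenerate, and multiplication by $g$ is self-adjoint. Moreover,
$\langle\cV^\alpha M,\cV^{\alpha'}M\rangle=0$ when $\alpha+\alpha'>2$.

\medskip\noindent
\textbf{(F3)} \emph{Multiplier ideals} \cite{V1,Bu}. For $0<\beta<1$, the class
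$[h\,\dd x\wedge\dd y]$ lies in $\cV^\beta$ if and only if $h$ lies in the multiplier
ideal $\cJ(g^{\beta-\epsilon})$, where $0<\epsilon\ll1$.

\medskip\noindent
\textbf{(F4)} \emph{Suspensions} \cite{St,V1,SS}. Let $F_g$ be the Milnor fiber of
$u^d-g(x,y)$, with monodromy $T$. The $d$-th roots of unity act by
$u\mapsto\lambda u$. For $0<j<d$, the part of $H^2(F_g)$ with character $\lambda^j$ has
spectral numbers $\alpha+j/d$, where $\alpha$ runs through those of $g$, and the
Jordan blocks correspond in the same way. The spectral numbers $\le1$ count the
piece $F^2$ of the Hodge filtration. On the unipotent part $H^2(F_g)_1$, the weight
filtration is the monodromy filtration centered at $3$. Thus
$\ker(T-1)=W_3H^2(F_g)_1$, and the quotient $\Gr^W_4H^2(F_g)_1$ has type $(2,2)$.

\medskip\noindent
\textbf{(F5)} \emph{Extension of one-forms} \cite[Corollary 1.4]{vSS}. Let $\eta$ be
a holomorphic $1$-form on a punctured neighborhood of an isolated surface
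singularity, and take a resolution whose exceptional divisor has simple normal
crossings. If $\dd\eta$ has at most simple poles along this divisor, then $\eta$
extends holomorphically across it.

\medskip
Varchenko and Scherk--Steenbrink \cite{SS} observed that multiplication by $g$ on
$\Gr_\cV M$ reflects the nilpotent part of the monodromy. Combined with (F2), their
observation gives the local estimate that we need. Put
\[ K=\{w\in H\mid tw\in\partial_t^{-1}H\}, \]
and let $K_{<\beta}$ be the image of $K$ in $H_{<\beta}$.

\begin{lem}\label{local}
For $0<\beta<1$, let $c(\beta)=\dim H_{<\beta}-\dim K_{<\beta}$. Then
\[ \mu-\tau\le c(\beta)+c(1-\beta)+n(\beta). \]
\end{lem}

\begin{proof}
The space $H/K\cong gM$ has dimension $\mu-\tau$. It carries the nondegenerate form
$(w,w')\mapsto\langle gw,w'\rangle$. Consider the elements $w\in H\cap\cV^\beta$ with
$(\partial_tt-\beta)w\in\cV^{>\beta}$. They form a subspace of codimension at most
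$n(\beta)$ in $H\cap\cV^\beta$, so their image $L$ in $H/K$ has codimension at most
$c(\beta)+n(\beta)$. For such $w$,
\[ tw-\beta\,\partial_t^{-1}w=\partial_t^{-1}(\partial_tt-\beta)w
   \in H\cap\cV^{>\beta+1}, \]
and hence $gw\in\cV^{>\beta+1}M$. By (F2), $L$ is orthogonal to the image $L'$ of
$H\cap\cV^{1-\beta}$, which has codimension $c(1-\beta)$. The codimensions of two
orthogonal subspaces add up to at least the dimension of the whole space.
\end{proof}

\section{Deformation Stable Hodge Numbers of the Cyclic Cover}\label{sec.hodge}

We return to the curve $C$. For $a\in\Sigma$, let $g_a$ be the germ of $f(x,y,1)$ at
$a$. The objects of Section \ref{sec.sing} attached to $g_a$ carry the index $a$.
For $0<k<d$, put
\[ \sigma_k=\sum_{a\in\Sigma}\dim H_{a,<k/d},\qquad
   n_k=\sum_{a\in\Sigma}n_a(k/d). \]
Consider the surface $V=V_0$ and its deformation
\[ V_s=\{u^d=f(x,y,z)+sz^d\}\subset\PP^3. \]
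The singular points of $V$ correspond to those of $C$. The total space of the family
is smooth, because $z\neq0$ on $\Sigma$. Hence $V_s$ is smooth for small $s\ne0$. At
the point over $a$, the function $s$ on the total space is $u^d-g_a$. Let $F_a$ and
$T_a$ be its Milnor fiber and monodromy. We give $H^2(V_s)$ the limit mixed Hodge
structure.

\begin{defn}
Let $HI^2(V)$ be the kernel of the restriction map
\begin{equation}\label{eq.res}
 H^2(V_s)\longrightarrow\bigoplus_{a\in\Sigma}H^2(F_a)/\ker(T_a-1).
\end{equation}
For $0<k<d$, let $\rho_k$ be the dimension of the part of $F^2HI^2(V)$ with character
$\lambda^{d-k}$.
\end{defn}

The notation is justified by the first assertion below, which shows that $HI^2(V)$
has the dimension \eqref{eq.BM}.

\begin{prop}\label{stable}
The map \eqref{eq.res} is surjective, and
\[ \rho_k=\binom{k-1}{2}-\sigma_k-n_k. \]
In particular, the right hand side is nonnegative.
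\end{prop}

\begin{proof}
The specialization sequence
\[ H^2(V_s)\longrightarrow\bigoplus_aH^2(F_a)\longrightarrow H^3(V) \]
is an exact sequence of mixed Hodge structures \cite{St}. It is compatible with the
covering group and with the semisimple part of the monodromy. By (F4), the target
of \eqref{eq.res} is
\begin{equation}\label{eq.target}
 \bigoplus_aH^2(F_a)_{\ne1}\ \oplus\ \bigoplus_a\Gr^W_4H^2(F_a)_1.
\end{equation}
The monodromy acts trivially on $H^3(V)$, so the non-unipotent part of $H^2(V_s)$
maps onto the first summand. Since $V$ is compact, $H^3(V)$ has weights at most $3$,
so the unipotent part maps onto the second summand. This proves surjectivity. By
strictness, the map is also surjective on $F^2$.

Now take the parts of $F^2$ with character $\lambda^{d-k}$. For $H^2(V_s)$, the
dimension is the same as for the usual Hodge filtration of a smooth fiber. The
holomorphic $2$-forms on that fiber with this character are the residues with
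numerators $u^{d-k-1}h$, $h\in S_{k-3}$. So the dimension is $\binom{k-1}2$. By (F4),
the first summand of \eqref{eq.target} contributes the spectral numbers $\alpha$ of
the germs $g_a$ with $\alpha+(d-k)/d<1$, of which there are $\sigma_k$. The second
summand contributes $n_k$.
\end{proof}

The weaker inequality $\sigma_k\le\binom{k-1}2$ is a case of Varchenko's spectral
bound \cite{V2}. The term $n_k$ in the proposition matches the one in Lemma
\ref{local}, so no hypothesis on the local monodromy is needed in what follows.

\begin{cor}\label{quarter}
Every reduced plane curve of degree $d\ge2$ satisfies
\[ \mu(C)-\tau(C)\le\bigl\lfloor\tfrac14(d-3)^2\bigr\rfloor. \]
\end{cor}

\begin{proof}
Sum Lemma \ref{local} over $\Sigma$, with $\beta=k/d$. By Proposition \ref{stable},
\[ \mu(C)-\tau(C)\le\sigma_k+n_k+\sigma_{d-k}\le\binom{k-1}2+\binom{d-k-1}2. \]
Take $k=\lfloor d/2\rfloor$.
\end{proof}

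We shall also need to describe these numbers by differential forms. Define
\[ \ev_k:S_{k-3}\longrightarrow\bigoplus_aH_{a,<k/d},\qquad
   h\longmapsto\bigl([h(x,y,1)\,\dd x\wedge\dd y]\bigr)_a, \]
and let $A_k$ be its kernel. By (F3), $A_k$ is the space of sections of
$\cO(k-3)\otimes\cJ((k/d-\epsilon)C)$. This sheaf has no $H^1$ by Nadel's vanishing
theorem \cite[Theorem 9.4.8]{La}. Thus $\ev_k$ is onto, and
\begin{equation}\label{eq.A}
 \dim A_k=\binom{k-1}2-\sigma_k=\rho_k+n_k.
\end{equation}

Let $X\to\PP^2$ be a log resolution of $C$ which is an isomorphism outside $\Sigma$.
Choose a projective resolution $\widetilde V\to V$ which maps to $X$, is an
isomorphism over the smooth part of $V$, and has a simple normal crossing
exceptional divisor.

\begin{lem}\label{adjoint}
A form $h\in S_{k-3}$ lies in $A_k$ if and only if the rational $2$-form
$u^{-k}h\Omega$ has at most simple poles along the exceptional curves of
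$\widetilde V$.
\end{lem}

\begin{proof}
By the definition of multiplier ideals, $h\in A_k$ if and only if the multivalued
form $f^{-k/d}h\Omega$ has order at least $-1$ along every exceptional curve of $X$.
Its order along the strict transform of $C$ is always greater than $-1$. So if
$h\in A_k$, this form is locally on $X$ a logarithmic $2$-form times a bounded
function, and its pullback to $\widetilde V$ has at most simple poles. Conversely,
every exceptional curve of $X$ is dominated by one of $\widetilde V$. Under pullback,
the order plus one is multiplied by the ramification index, and so keeps its sign.
\end{proof}

\begin{remark}\label{strict}
It is essential to truncate strictly below $k/d$. If the spectral numbers equal to
$k/d$ are retained, the evaluation map need not be onto. Its cokernel is then the
superabundance that computes the Alexander polynomial \cite{Es,Li}.
\end{remark}

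\section{Maps from Syzygies to Truncated Brieskorn Lattices}\label{sec.syz}

Corollary \ref{quarter} ignores the subspaces $K_{a,<\beta}$. We now bound their
dimensions from below by means of syzygies. The tool is the divergence, which also
appears as a differential in the pole order spectral sequence of $f$; compare
\cite{DS3}.

Let $0<k<d$, and let $\zeta$ be a syzygy of degree $k-2$. Put
$\eta_\zeta=\iota_E\iota_\zeta\vol$. Contracting the identity
$\dd f\wedge\iota_\zeta\vol=0$ with $E$, and using Cartan's formula, we obtain
\begin{equation}\label{eq.eta}
 \dd f\wedge\eta_\zeta=d\cdot f\,\iota_\zeta\vol,\qquad
 \dd\eta_\zeta=k\,\iota_\zeta\vol-(\dv\zeta)\,\Omega.
\end{equation}
The form $u^{-k}\eta_\zeta$ has weight zero and is annihilated by $\iota_E$. It is
therefore a rational $1$-form on $V$, and \eqref{eq.eta} gives
\begin{equation}\label{eq.deta}
 \dd(u^{-k}\eta_\zeta)=-u^{-k}(\dv\zeta)\,\Omega.
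\end{equation}

\begin{lem}\label{forms}
Let $\beta=k/d$, and let $\zeta$ be a syzygy of degree $k-2$.
\begin{itemize}
\item[(a)] The element $\ev_k(\dv\zeta)$ lies in the image of
$\bigoplus_aK_{a,<\beta}$ under the endomorphism $\partial_tt-\beta$ of
$\bigoplus_a\cG_a/\cV^\beta$.
\item[(b)] If $\dv\zeta\in A_k$, then $u^{-k}\eta_\zeta$ is holomorphic on
$\widetilde V$, and $\dv\zeta=0$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Restrict all forms to the plane $z=1$, and let $w\in H_a$ be the class of
$d\cdot\iota_\zeta\vol$. By \eqref{eq.eta}, $tw=[\dd g_a\wedge\eta_\zeta]$. Hence
$w\in K_a$, and
\[ (\partial_tt-\beta)w=[\dd\eta_\zeta]-k\,[\iota_\zeta\vol]
   =-[(\dv\zeta)\,\dd x\wedge\dd y]. \]

(b) Near a smooth point of $C$, work in an affine chart of $\PP^2$. The first
identity of \eqref{eq.eta} shows that $\eta_\zeta=b\,\dd f+f\eta'$, with $b$ and
$\eta'$ holomorphic. Since $f=u^d$ on $V$,
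\[ u^{-k}\eta_\zeta=d\cdot b\,u^{d-1-k}\dd u+u^{d-k}\eta'. \]
Thus $u^{-k}\eta_\zeta$ is holomorphic on the smooth part of $V$. By \eqref{eq.deta},
Lemma \ref{adjoint} and (F5), it is holomorphic on $\widetilde V$. A holomorphic
form on a smooth projective surface is closed, so $\dv\zeta=0$.
\end{proof}

Given a nonzero syzygy $\xi$ of degree $r$, put
\[ e_k=\dim\{h\in S_{k-2-r}\mid\dv(h\xi)=0\}. \]
In classical terms, these $h$ are the polynomial Jacobi multipliers of $\xi$ of
degree $k-2-r$.

\begin{thm}\label{ineq}
Let $\xi$ be a nonzero syzygy of degree $r\ge1$, not necessarily of least degree.
If $r\le k\le d-r$, then
\[ c_2\bigl(\cT(-\log C)(r-1)\bigr)\le
   \chi(U)+(e_k-\rho_k)+(e_{d-k}-\dim A_{d-k}). \]
\end{thm}

\begin{proof}
Let $j$ be $k$ or $d-k$. Since $j\ge r$, the space $\dv(S_{j-2-r}\,\xi)$ has
dimension $\binom{j-r}2-e_j$. The map $\ev_j$ is injective on this space by Lemma
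\ref{forms}(b). By Lemma \ref{forms}(a), its image has dimension at most
$\sum_a\dim K_{a,<j/d}$. Therefore
\[ \sum_ac_a(j/d)\le\sigma_j-\binom{j-r}2+e_j. \]
Insert these two inequalities into Lemma \ref{local}, summed over $\Sigma$ with
$\beta=k/d$. Then substitute Proposition \ref{stable} for $\sigma_k+n_k$, and
\eqref{eq.A} for $\sigma_{d-k}$. Since
\[ \binom{j-1}2-\binom{j-r}2=\tfrac12(r-1)(2j-r-2), \]
the result is
\[ \mu(C)-\tau(C)\le(r-1)(d-2-r)+(e_k-\rho_k)+(e_{d-k}-\dim A_{d-k}). \]
By \eqref{eq.c2}, this is the assertion.
\end{proof}

A nonzero form $\gamma\in S$ is a \emph{Darboux polynomial} of $\xi$ if
$\xi(\gamma)=\kappa\gamma$ for some $\kappa\in S_{r-1}$, called its \emph{cofactor}.
Every factor of a Darboux polynomial is again one. The next lemma usually disposes
of the last term in Theorem \ref{ineq}.

\begin{lem}\label{cofactor}
If $\xi$ has a Darboux polynomial with nonzero cofactor, then $e_k\le\dim A_k$ for
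all $0<k<d$.
\end{lem}

\begin{proof}
Let $\xi(\gamma)=\kappa\gamma$ with $\kappa\ne0$, and put
$\theta=\dd\log(\gamma^d/f^{\deg\gamma})$. Then $\theta(E)=0$ and
$\theta(\xi)=d\cdot\kappa$. Let $h\in S_{k-2-r}$ satisfy $\dv(h\xi)=0$. Contracting
$\theta\wedge\iota_{h\xi}\vol=d\cdot h\kappa\,\vol$ with $E$ gives
\[ \theta\wedge u^{-k}\eta_{h\xi}=-d\cdot u^{-k}h\kappa\,\Omega. \]
On $\widetilde V$, the form $\theta$ has at most simple poles, and
$u^{-k}\eta_{h\xi}$ is holomorphic by Lemma \ref{forms}(b). So $h\kappa\in A_k$ by
Lemma \ref{adjoint}. The map $h\mapsto h\kappa$ is injective.
\end{proof}

\section{The Freeness Defect and the Euler Characteristic}\label{sec.main}

\begin{thm}\label{main}
Every reduced curve $C\subset\PP^2$, with complement $U$, satisfies
$\nu(C)\le\max\{\chi(U),0\}$.
\end{thm}

The theorem is the combination of Propositions \ref{reduction} and \ref{pencil}
below.

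\begin{prop}\label{reduction}
Suppose that $\nu(C)>\max\{\chi(U),0\}$, and let $\xi$ be a nonzero syzygy of least
degree $r$. Then $r\ge1$ and $d\ge2r+3$. Moreover, there are coprime integers
$1\le p<q$ and irreducible forms $P\in S_q$, $Q\in S_p$ with the following
properties.
\begin{itemize}
\item[(a)] The form $P^p+cQ^q$ is irreducible for every $c\ne0$.
\item[(b)] The kernel of $\xi:S\to S$ is $\C[P,Q]$.
\item[(c)] Up to a scalar, $\iota_\xi\vol=\dd P\wedge\dd Q$. In particular,
$\dv\xi=0$ and $r=p+q-2$.
\end{itemize}
\end{prop}

\begin{proof}
As $C$ is not free, $r\ge1$. Theorem \ref{dimca} and Corollary \ref{quarter} exclude
$r\ge d/2$. Thus $r<d/2$, and $\nu(C)$ is the left hand side in Theorem \ref{ineq}.
Apply that theorem with $k=r$ and with $k=r+1$. In both cases $e_k=0$ for reasons of
degree, and $\rho_k\ge0$. Hence
\[ e_{d-r}>\dim A_{d-r},\qquad e_{d-r-1}>\dim A_{d-r-1}. \]
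By Lemma \ref{cofactor}, every Darboux polynomial of $\xi$ lies in $\ker\xi$.
Furthermore, there are nonzero forms $h_1\in S_{d-2r-2}$ and $h_2\in S_{d-2r-3}$ with
$\dv(h_i\xi)=0$. In particular $d\ge2r+3$. The $h_i$ are Darboux polynomials with
cofactor $-\dv\xi$. It follows that $\dv\xi=0$ and $h_1,h_2\in\ker\xi$.

The rational functions on $\PP^2$ annihilated by $\xi$ form an algebraically closed
subfield of $\C(\PP^2)$. It is a proper subfield, since $\xi(f)=0$ prevents $\xi$
from being a multiple of $E$. It contains $h_1^d/(h_2^df)$, which is nonconstant
because $f$ is reduced. By L\"uroth's theorem the subfield is $\C(\varphi)$, where
$\varphi=R/R'$ for coprime forms $R,R'$. From $R'\xi(R)=R\,\xi(R')$ we see that $R$ and
$R'$ are Darboux polynomials. Thus all members of the pencil spanned by $R$ and
$R'$, and all their factors, lie in $\ker\xi$.

If $\gamma,\gamma'$ are nonproportional irreducible forms in $\ker\xi$, then
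$\gamma^{\deg\gamma'}/\gamma'^{\deg\gamma}$ is a nonconstant rational function of
$\varphi$. Its zero set is therefore a union of members of the pencil. Consequently,
every member is a power of an irreducible form, and every irreducible form in
$\ker\xi$ arises in this way.

We recall the classical argument showing that at most two members are multiple.
Suppose that three members have multiplicities $m_1,m_2,m_3\ge2$. The corresponding
triangle group has a nontrivial finite quotient. This gives a connected cover of
$\PP^1$ of degree greater than one, branched only at the three points, with
ramification indices dividing the $m_i$. Its normalized pullback under $\varphi$ is
unramified over the complement of the base points, which is simply connected. So
$\varphi$ factors through the cover, although $\C(\varphi)$ is algebraically closed
in $\C(\PP^2)$. This is a contradiction. Similarly, the multiplicities of two members
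are coprime, since otherwise a generator of $\C(\varphi)$ would be a proper power in
$\C(\PP^2)$.

The pencil is thus spanned by $P^p$ and $Q^q$, where $P,Q$ are irreducible,
$p\le q$ are coprime, and (a) and (b) hold. We have $\deg P=ql$ and $\deg Q=pl$ for
some integer $l$. Since $h_1,h_2\in\C[P,Q]$ have consecutive degrees, $l=1$.

Define $\xi'$ by $\iota_{\xi'}\vol=\dd P\wedge\dd Q$. Both $\xi$ and $\xi'$ annihilate
$P$ and $Q$, and the coefficients of $\xi$ are coprime by the minimality of $r$. So
$\xi'=h\xi$ for a form $h$, and $\xi(h)=\dv\xi'=0$. Suppose that $h$ has an irreducible
factor $\gamma$; then $\gamma\in\C[P,Q]$. At a general point of
$\{\gamma=0\}\subset\C^3$, the covector $\dd\gamma$ is a nonzero combination of
$\dd P$ and $\dd Q$ that vanishes on $E$. But $\dd P(E)=qP$ and $\dd Q(E)=pQ$ do not
both vanish there. Hence $\dd P$ and $\dd Q$ are independent at that point, which
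contradicts the vanishing of $h$. This proves (c). Finally, $r\ge1$ excludes
$p=q=1$, so $p<q$.
\end{proof}

Until the end of the proof of Theorem \ref{main}, we fix $\xi,r,P,Q,p,q$ with
$r\ge1$ and with the properties (a)--(c). We call the irreducible curves $\{P=0\}$,
$\{Q=0\}$ and $\{P^p+cQ^q=0\}$, $c\ne0$, the \emph{leaves}. Those of the last kind are
\emph{ordinary}. Any two leaves meet exactly in the finite nonempty set
$B=\{P=Q=0\}$. For a leaf $\Gamma$, the curve $\Gamma^\circ=\Gamma-B$ is irreducible and
affine. Hence $\chi(\Gamma^\circ)\le1$, and equality forces $B$ to be a single point.

If $C'$ is a finite union of leaves, then $\xi$ is a section of $\cT(-\log C')(r-1)$.
Let $Z(C')$ be its zero scheme. We allow $C'=\emptyset$. The scheme $Z(\emptyset)$ is
finite. Indeed, at a point outside $B$ where $\xi$ is proportional to $E$, the
equations $\xi(P)=\xi(Q)=0$ force $\xi=0$, and the proof of (c) shows that
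$\dd P\wedge\dd Q$ vanishes along no curve.

Near a point $a\in\Gamma^\circ$, a local coordinate on the base of the pencil pulls
back to a power of a reduced local equation of $\Gamma$. The vector field induced
by $\xi$ annihilates this equation and has isolated zeros, so it is a unit times the
Hamiltonian field of the equation. Therefore
\begin{equation}\label{eq.milnor}
 \len_aZ(\emptyset)=\mu(\Gamma,a)\qquad\text{for }a\in\Gamma^\circ.
\end{equation}

\begin{lem}\label{add}
Let $\Gamma$ be a leaf not contained in $C'$. Then $Z(C'\cup\Gamma)\subset Z(C')$. At
every point of $\Gamma\cap Z(C')$, this inclusion of schemes is strict.
\end{lem}

\begin{proof}
At a given point, let $L\subset L'$ be the stalks of the duals of $\cT(-\log C')$ and
$\cT(-\log(C'\cup\Gamma))$. Evaluation on $\xi$ maps them onto the ideals
$I\subset I'$ of the two schemes. Suppose that the point lies in $Z(C')$ and that
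$I=I'$. Then $L'=L+\ker(L'\to I')$. The two generators of $I'$ form a regular
sequence, so the kernel is generated by their Koszul relation and lies in
$\mathfrak mL'$. Nakayama's lemma gives $L=L'$. This is impossible at a point of
$\Gamma$, since the two sheaves differ at the general points of $\Gamma$.
\end{proof}

In particular, every $Z(C')$ is finite, and its length is the Chern number
\eqref{eq.c2} of $C'$. Let us call $C'$ \emph{good} if
$\len Z(C')\le\chi(\PP^2-C')$.

\begin{lem}\label{good}
A union $C'$ of leaves, of degree $d'$, is good in each of the following cases:
\begin{itemize}
\item[(i)] $C'$ consists of two ordinary leaves;
\item[(ii)] $C'$ consists of one ordinary leaf and $\{P=0\}$;
\item[(iii)] $C'$ consists of one ordinary leaf, with or without $\{Q=0\}$, and
$d'\ge2r+3$.
\end{itemize}
\end{lem}

\begin{proof}
By (b) and (c), $e_k$ is the number of ways to write $k=iq+jp$ with $i,j\ge1$. It
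vanishes if $k\le pq$ and $k$ is divisible by $p$ or by $q$. By Theorem \ref{ineq},
applied to $C'$, it suffices to find $k\in[r,d'-r]$ such that $k$ and $d'-k$ are both
of this kind. Note that $r=p+q-2<pq$.

In case (i), $d'=2pq$ and we take $k=pq$. In case (ii), $d'=pq+q$. We take $k=q$ if
$p\le2$, and $k=2q$ if $p\ge3$. In case (iii), $d'$ is $pq$ or $pq+p$, and any multiple
of $p$ in $[r,d'-r]$ will do. This interval contains $d'-2r+1\ge4$ integers, which is
enough if $p\le2$. If $p\ge3$, it contains at least $(p-2)(q-2)+1\ge p$ integers.
\end{proof}

\begin{prop}\label{pencil}
In the situation described in the conclusion of Proposition \ref{reduction}, one has
$\nu(C)\le\max\{\chi(U),0\}$.
\end{prop}

\begin{proof}
By (b), $C$ is a union of leaves, say $m$ of them. By Theorem \ref{dimca},
$\nu(C)=\len Z(C)$. So we must show that $C$ is good or that $Z(C)$ is empty. Since
$d\ge2r+3>p+q$, at least one leaf of $C$ is ordinary. If $m\le2$, Lemma \ref{good}
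applies to $C$ itself. Let $m\ge3$. We distinguish two cases.

\medskip
\emph{Case 1: either $Z(C)$ meets $B$, or no leaf $\Gamma\subset C$ has $\Gamma^\circ$
smooth with $\chi(\Gamma^\circ)=1$.} The curve $C$ contains a good curve of type (i)
or (ii). Add the remaining leaves to it one at a time. When $\Gamma$ is added to
$C'$, the Euler characteristic of the complement decreases by $\chi(\Gamma^\circ)$.
If $\chi(\Gamma^\circ)\le0$, goodness is preserved by the first part of Lemma
\ref{add}.

Suppose that $\chi(\Gamma^\circ)=1$. We claim that $\Gamma$ meets $Z(C')$. This is clear
if $Z(C)$ meets $B$, because $Z(C)\subset Z(C')$. Otherwise $\Gamma^\circ$ has a
singular point, which is not on $C'$ and lies in $Z(C')$ by \eqref{eq.milnor}. By the
second part of Lemma \ref{add}, the length of the zero scheme decreases by at least
one, and goodness is again preserved. Thus $C$ is good.

\medskip
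\emph{Case 2: $Z(C)\cap B=\emptyset$, and some leaf $\Gamma\subset C$ has
$\Gamma^\circ$ smooth with $\chi(\Gamma^\circ)=1$.} Then $B$ is a point, and $Z(C)$ is
disjoint from $\Gamma$ by \eqref{eq.milnor}. The affine surface $W=\PP^2-\Gamma$ has
$\chi(W)=1$. The pencil defines a morphism $W\to\C$, whose reduced fibers $G_b$ are
the other leaves with $B$ removed. Let $G$ be a general fiber, let $\mu_b$ be the sum
of the Milnor numbers of $G_b$, and put $\delta_b=\chi(G_b)-\chi(G)$. We claim that
\begin{equation}\label{eq.suzuki}
 \delta_b\ge\mu_b.
\end{equation}

This is a form of Suzuki's inequality \cite{Su}, and we include a proof. Embed $W$
as a closed subvariety of an affine space. Take a large closed ball $D$, with
boundary transverse to $G_b$, which contains the singular points of $G_b$ and is such
that $G_b\cap D$ is a deformation retract of $G_b$. Let $l$ be the multiplicity of the
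fiber over $b$, and take $G$ close to $G_b$. Away from the singular points, $G\cap D$
is an $l$-fold cover of $G_b\cap D$. Near each singular point it consists of $l$
Milnor fibers. Hence $\chi(G\cap D)=l(\chi(G_b)-\mu_b)$. Each component of the closure
of $G-D$ has nonempty boundary, and is noncompact by the maximum principle. Its Euler
characteristic is thus at most zero, and $\chi(G)\le l(\chi(G_b)-\mu_b)$. Together
with $\chi(G)\le1$, this implies $\chi(G)\le\chi(G_b)-\mu_b$, as claimed.

Let $\delta'$ be the sum of the $\delta_b$ over the $m-1$ fibers contained in $C$, and
let $\delta''$ be the sum over all other fibers. Put $\delta=\delta'+\delta''$. From
$\chi(W)=1$ we get $\chi(G)=1-\delta$, and so
\[ \chi(U)=1-(m-1)(1-\delta)-\delta'=(m-2)(\delta-1)+\delta''. \]
On the other hand, \eqref{eq.milnor}, \eqref{eq.suzuki} and Lemma \ref{add} give
\[ \len Z(C)\le\sum_{G_b\subset C}\max\{\delta_b-1,0\}+\delta''. \]
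If $\delta=0$, then $Z(C)$ is empty. If $\delta\ge1$, the right hand side is at most
$(\delta-1)+\delta''$, which is at most $\chi(U)$ because $m\ge3$.
\end{proof}

Propositions \ref{reduction} and \ref{pencil} show that the inequality
$\nu(C)>\max\{\chi(U),0\}$ leads to a contradiction. This proves Theorem \ref{main}.

\begin{cor}\label{cusp}
Let $C$ be an irreducible plane curve of geometric genus $g$, with $m_a$ branches at
the singular point $a$. Then
\[ \nu(C)\le1+b_1(C)=1+2g+\sum_{a\in\Sigma}(m_a-1). \]
In particular, every rational cuspidal plane curve is free or nearly free.
\end{cor}

\begin{proof}
We have $\chi(U)=3-\chi(C)=1+b_1(C)$.
\end{proof}

\section{Examples}\label{sec.ex}

\begin{example}{\it The sextic with nine cusps.}\\
Let $C$ be the dual curve of a smooth cubic, and let $k=5$. A cusp has spectral
numbers $5/6$ and $7/6$, and its monodromy has finite order. So $\sigma_5=n_5=0$ and
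$\rho_5=6$. If the spectral number $5/6$ were retained, as in Remark \ref{strict}, we
would impose nine conditions on the six-dimensional space of conics. The analogue of
Proposition \ref{stable} for that truncation is therefore false.
\end{example}

\begin{example}{\it A quintic for which both bounds are attained.}\\
Let $f=x^2y^2z+x^5+y^5$. The curve is irreducible and has one singular point, with
$\mu=11$ and $\tau=10$. Equality holds in Corollary \ref{quarter}, and $\chi(U)=2$.
A syzygy of degree one would give $\nu(C)=3$ by Theorem \ref{dimca}, which Theorem
\ref{main} forbids. So the least degree of a syzygy is at least two, and Theorem
\ref{dimca} gives $\nu(C)=2=\chi(U)$.
\end{example}

\begin{example}{\it Hyperosculating conics.}\\
Let $f=\prod_{i=1}^m(xz-y^2+c_ix^2)$, with distinct constants $c_i$. The $m$ conics
meet only at $(0:0:1)$, so $\chi(U)=2-m$. Theorem \ref{main} recovers the known fact
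that these curves are free for $m\ge2$. They are unions of leaves for $P=xz-y^2$ and
$Q=x$. For $m\ge3$ they show that the pencils of Section \ref{sec.main} do require
separate treatment, and that the maximum in Theorem \ref{main} cannot be omitted.
\end{example}

\begin{example}{\it Rational cuspidal curves of degree $35$.}\\
This is the first degree beyond the range $d\le34$ of \cite{DS2}. Such a curve has
$\mu(C)=34\cdot33=1122$, and Corollary \ref{quarter} gives $\tau(C)\ge866$. If the
least degree $r$ of a syzygy is at most $17$, then Corollary \ref{cusp} and Theorem
\ref{dimca} leave only two possible values,
\[ \tau(C)=34^2-r(34-r)\qquad\text{and}\qquad\tau(C)=34^2-r(34-r)-1. \]
The curve is free in the first case and nearly free in the second.
\end{example}

\begin{thebibliography}{BBM}

\bibitem[BBM]{BBM} M. Banagl, N. Budur and L. Maxim, \emph{Intersection spaces,
perverse sheaves and type IIB string theory}, Adv. Theor. Math. Phys. \textbf{18}
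(2014), 363--399.

\bibitem[BM]{BM} M. Banagl and L. Maxim, \emph{Deformation of singularities and the
homology of intersection spaces}, J. Topol. Anal. \textbf{4} (2012), 413--448.

\bibitem[Bu]{Bu} N. Budur, \emph{On Hodge spectrum and multiplier ideals}, Math.
Ann. \textbf{327} (2003), 257--270.

\bibitem[D1]{D1} A. Dimca, \emph{On rational cuspidal plane curves, and the local
cohomology of Jacobian rings}, Comment. Math. Helv. \textbf{94} (2019), 689--700.

\bibitem[D2]{D2} A. Dimca, \emph{On free curves and related open problems}, Rev.
Roumaine Math. Pures Appl. \textbf{69} (2024).

\bibitem[DS1]{DS1} A. Dimca and G. Sticlaru, \emph{Free and nearly free curves vs.
rational cuspidal plane curves}, Publ. Res. Inst. Math. Sci. \textbf{54} (2018),
163--179.

\bibitem[DS2]{DS2} A. Dimca and G. Sticlaru, \emph{On the freeness of rational
cuspidal plane curves}, Mosc. Math. J. \textbf{18} (2018), 659--666.

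\bibitem[DS3]{DS3} A. Dimca and G. Sticlaru, \emph{A computational approach to
Milnor fiber cohomology}, Forum Math. \textbf{29} (2017), 831--846.

\bibitem[Es]{Es} H. Esnault, \emph{Fibre de Milnor d'un c\^one sur une courbe plane
singuli\`ere}, Invent. Math. \textbf{68} (1982), 477--496.

\bibitem[He]{He} C. Hertling, \emph{Frobenius manifolds and moduli spaces for
singularities}, Cambridge Tracts in Math. 151, Cambridge Univ. Press, 2002.

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry II},
Springer, 2004.

\bibitem[Li]{Li} A. Libgober, \emph{Alexander invariants of plane algebraic curves},
Singularities, Part 2 (Arcata, 1981), Proc. Sympos. Pure Math. 40, Amer. Math. Soc.,
1983, 135--143.

\bibitem[Sa]{Sa} M. Saito, \emph{On the structure of Brieskorn lattice}, Ann. Inst.
Fourier \textbf{39} (1989), 27--72.

\bibitem[SS]{SS} J. Scherk and J. Steenbrink, \emph{On the mixed Hodge structure on
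the cohomology of the Milnor fibre}, Math. Ann. \textbf{271} (1985), 641--665.

\bibitem[St]{St} J. Steenbrink, \emph{Mixed Hodge structure on the vanishing
cohomology}, Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff,
1977, 525--563.

\bibitem[vSS]{vSS} D. van Straten and J. Steenbrink, \emph{Extendability of
holomorphic differential forms near isolated hypersurface singularities}, Abh. Math.
Sem. Univ. Hamburg \textbf{55} (1985), 97--110.

\bibitem[Su]{Su} M. Suzuki, \emph{Sur les op\'erations holomorphes du groupe additif
complexe sur l'espace de deux variables complexes}, Ann. Sci. \'Ecole Norm. Sup. (4)
\textbf{10} (1977), 517--546.

\bibitem[V1]{V1} A. N. Varchenko, \emph{Asymptotic Hodge structure in the vanishing
cohomology}, Math. USSR Izv. \textbf{18} (1982), 469--512.

\bibitem[V2]{V2} A. N. Varchenko, \emph{On semicontinuity of the spectrum and an
upper estimate for the number of singular points of a projective hypersurface},
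Soviet Math. Dokl. \textbf{27} (1983), 735--739.

\bibitem[W]{W} U. Walther, \emph{The Jacobian module, the Milnor fiber, and the
$D$-module generated by $f^s$}, Invent. Math. \textbf{207} (2017), 1239--1287.

\end{thebibliography}

\end{document}
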